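# The exact regularity of Mumford–Shah crack tips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal regularity of the jump set of a planar Mumford–Shah minimizer at a crack tip. It is $C^{2,\alpha_1}$, where $\alpha_1=0.389\ldots$ is determined by an explicit transcendental equation. The curvature vanishes at the tip even in the presence of a bounded fidelity term. Without fidelity term, either the crack is straight near the tip, or its exact Hölder class belongs to an explicit discrete list. Every class in the list is attained by an absolute minimizer. To show this, we construct curved critical crack tips and prove that every critical crack tip is an absolute minimizer in a small disc.

## 1. Introduction

Identify $\mathbb R^2$ with $\mathbb C$. For $\lambda\ge0$ and $g\in L^\infty$ put
$$E(u,K;U)=\int_{U\setminus K}|\nabla u|^2+\mathcal H^1(K\cap U),\qquad E_\lambda=E+\lambda\int_U(u-g)^2 .$$
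A *minimizer* is a reduced absolute minimizer under compactly supported perturbations, with no topological restriction on competitors. Equivalently, it is a local minimizer in $SBV$ with $K=\overline{S_u}$. The model crack tip is $(u_0,K_0)$, where
$$K_0=[0,\infty),\qquad u_0+iw_0=\sqrt{2z/\pi},\quad 0<\arg z<2\pi .$$

### Previous results

David [Da] showed that a minimizing crack close to a radius is a single arc. Andersson and Mikayelyan [AM] proved, for $\lambda=0$, a pointwise $C^{2,\alpha}$ estimate at its endpoint for every $\alpha<\alpha_1$. De Lellis, Focardi and Ghinassi [DFG] proved, for $\lambda=0$, that the arc is $C^{2,\alpha}$ up to the endpoint for some $\alpha>0$, with vanishing curvature there. Their proof also covers critical points close to the model. For $\lambda>0$, De Lellis and Focardi [DF, Theorem 1.3.3] obtained $C^{1,\alpha}$ regularity for some $\alpha>0$. The recent solutions of the Mumford–Shah conjecture by Deangelis [De] and OpenAI [O] describe the whole jump set as a locally finite union of $C^1$, respectively $C^{1,\alpha}$, arcs.

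In the converse direction, critical points of $E$ are locally minimizing near regular points (Mora and Morini [MM]). Mora [M] proved a result of this type at triple junctions. Both proofs use calibrations, which do not exist for the crack tip [CP]. Bonnet and David [BD] proved that the straight tip $(u_0,K_0)$ is minimizing; see also [DDF].

### New results

For $X\in C_c^1$, with $\tau$ the unit tangent to $K$, write
$$\delta E(u,K)[X]=\int\big(|\nabla u|^2\operatorname{div}X-2\nabla u\cdot\nabla X\,\nabla u\big)+\int_K\tau\cdot\nabla X\,\tau\,d\mathcal H^1 .$$

**Definition.** Let $B$ be a disc centred at $0$. Let $K=\{t+if(t):t\ge0\}\cap B$, where $f\in C^{1,a}$ for some $a>0$ and $f(0)=f'(0)=0$. Let $u\in H^1\cap L^\infty(B\setminus K)$, with upper and lower traces $u^\pm$ on $K$. We call $(u,K)$ a *$\Lambda$-tip* if
$$\Big|\int\nabla u\cdot\nabla\psi\Big|\le\Lambda\int|\psi|,\qquad 
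|\delta E(u,K)[X]|\le\Lambda\Big(\int|X||\nabla u|+\int_K|X||u^+-u^-|\Big) \tag{1.1}$$
for all $\psi\in H^1(B\setminus K)$ vanishing near $\partial B$ and all $X\in C^1_c(B;\mathbb R^2)$. A *critical tip* is a $0$-tip.

By [DF, Theorem 1.3.3], a minimizer of $E_\lambda$ whose crack is close to a radius is a $\Lambda$-tip near the endpoint, after a rigid motion. Indeed, outer and inner variations give (1.1) with $\Lambda=2\lambda(\|u\|_\infty+\|g\|_\infty)$. So the results below apply under the hypotheses of [DFG, Theorems 1.1 and 1.2].

The positive solutions of
$$\tan(\pi\mu)=\pi\,\frac{\mu(\mu+1)}{2\mu+1} \tag{1.2}$$
are $\mu_k=k+\alpha_k$, $k\ge1$, with $0<\alpha_k<\frac12$ (Lemma 2.2). Numerically, $\alpha_1=0.389\ldots$ The numbers $\mu_k+\frac12$ appear in [AM, DFG] as homogeneities of the linearized problem. Let $\kappa(\ell)$ be the signed curvature of $K$ at arclength $\ell$ from the tip.

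**Theorem A (optimal regularity).** The crack of a $\Lambda$-tip is $C^{1,1}$ up to the tip, and there is $c\in\mathbb R$ such that
$$\kappa(\ell)=c\,\ell^{\alpha_1}+O(\ell^{\beta})\quad\text{a.e., for every }\beta<\tfrac12 .$$
The crack is $C^{2,\alpha_1}$ up to the tip if $\Lambda=0$, or if $(u,K)$ minimizes $E_\lambda$ with $g\in C^{0,\alpha_1}$.

**Theorem B (dichotomy).** For a critical tip, either $K$ is a segment near $0$, or there are $k\ge1$ and $c\neq0$ such that
$$\kappa(\ell)=(c+o(1))\,\ell^{\mu_k-1}. \tag{1.3}$$
In the second case $K$ is $C^{k+1,\alpha_k}$ up to the tip, and is not $C^{k+1,\alpha}$ for any $\alpha>\alpha_k$. In particular, a crack that is $C^\infty$ up to its tip is straight near the tip.

**Theorem C (minimality).** Every critical tip is a minimizer of $E$ in some disc $B_r(0)$.

**Theorem D (sharpness).** For every $k\ge1$ and $c\ne0$ there is a minimizer of $E$ in a disc with a tip satisfying (1.3). In particular, $\alpha_1$ is the best exponent in [DFG, Theorem 1.2].

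**Corollary E.** Let $(u,K)$ minimize $E_\lambda$. At every regular point, tip and triple junction, the arcs of $K$ are $C^{1,1}$ up to that point. They are $C^{2,\alpha_1}$ if $\lambda=0$ or $g\in C^{0,\alpha_1}$.

By [De] or [O], these are all the interior points of $K$. Corollary E therefore gives the Mumford–Shah conjecture with the optimal regularity of the arcs. Our proofs do not use those two preprints.

We reduce the problem to boundary equations for one holomorphic function and analyse them by the Mellin transform, as in Kondrat'ev's theory [K]. Theorem C combines a second variation estimate with a penalization argument in the spirit of Bonacini and Morini [BM]. Constants in asymptotic estimates may depend on the given tip.

## 2. Preliminaries

### Euler–Lagrange equations

The first inequality in (1.1) says that $|\Delta u|\le\Lambda$, with Neumann conditions on both sides of $K$. So away from $0$, $\nabla u$ is continuous up to each side. Integrate by parts in $\delta E$ and let the support of $X$ shrink to $K$. This shows that the tangent is locally Lipschitz away from $0$, and
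$$|\kappa-J|\le\Lambda|u^+-u^-|,\qquad J:=|\nabla u^-|^2-|\nabla u^+|^2 . \tag{2.1}$$
For minimizers with continuous $g$ one has the standard identity (see [AFP, Section 7.4])
$$\kappa=J+\lambda\big((u^--g)^2-(u^+-g)^2\big). \tag{2.2}$$
Conversely, if $u$ is harmonic with Neumann conditions and $\kappa=J$, then $\delta E[X]=0$ for all $X$ vanishing near $0$. Finally, integration by parts outside a small disc gives
$$\delta E(b\operatorname{Re}\sqrt z,K_0)[X]=\big(\tfrac\pi2b^2-1\big)X_1(0). \tag{2.3}$$

### Weighted spaces

Put $D=x\,d/dx$. We write $f=O(x^{\gamma-})$ if $f=O(x^{\gamma'})$ as $x\to0$ for all $\gamma'<\gamma$. For $0<a<1$, the space $C^{j,a}_\gamma$ of functions on the line or the half-line has the norm
$$\sup_r\ r^{-\gamma}\|f(r\,\cdot)\|_{C^{j,a}(1\le|x|\le2)} .$$
For functions defined only near $0$, the supremum is over small $r$. Half-discs are always upper half-discs centred at $0$.

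**Lemma 2.1.** Let $\gamma>0$ be a non-integer and $n=\lceil\gamma\rceil$.

(a) For real $f\in C^{j,a}_\gamma(\mathbb R)$, the function
$$\mathcal Sf(\zeta)=\frac1\pi\int_{\mathbb R}\Big(\frac\zeta t\Big)^n\frac{f(t)}{t-\zeta}\,dt$$
is holomorphic in the upper half-plane, continuous on its closure, and bounded by $C\|f\||\zeta|^\gamma$. Its imaginary part on $\mathbb R$ is $f$, and the map $f\mapsto\mathcal Sf|_{\mathbb R}$ is bounded on $C^{j,a}_\gamma(\mathbb R)$.

(b) Let $h$ be holomorphic in a half-disc and continuous up to the diameter, with $\operatorname{Im}h\in C^{j,a}_\gamma$ there. Then there is a real polynomial $P$ of degree less than $\gamma$ such that $h-P=O(|\zeta|^\gamma)$, and $h-P\in C^{j,a}_\gamma$ on the diameter.

*Proof.* (a) By scaling it suffices to consider $1\le|\zeta|\le2$. The contributions of $|t|<\frac12$ and $|t|>4$ are bounded with all their derivatives, because $n-1<\gamma<n$. The Plemelj–Privalov theorem applies to the remaining part.

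(b) Let $\chi$ be a cutoff equal to $1$ near $0$. By Schwarz reflection, $h-\mathcal S(\chi\operatorname{Im}h)$ is a convergent real power series near $0$. ∎

### The exponents

Put $s_k=2\mu_k$ and
$$\mathcal D(s)=\pi s(s+2)\cos\tfrac{\pi s}2-4(s+1)\sin\tfrac{\pi s}2 .$$

**Lemma 2.2.** The zeros of $\mathcal D$ in $\operatorname{Re}s>0$ are real and simple. They are the numbers $s_k$, $k\ge1$, and $s_k\in(2k,2k+1)$.

*Proof.* With $s=2\nu-1$ we have $\mathcal D=\pi(4\nu^2-1)\sin\pi\nu+8\nu\cos\pi\nu$. This does not vanish at positive integers $\nu$. The partial fraction expansion of the cotangent gives
$$\mathcal D=\sin(\pi\nu)\,(\nu^2-\tfrac14)\,q(\nu^2),\qquad q(z)=4\pi+\frac{16}\pi\sum_{n\ge1}\frac{n^2}{n^2-\frac14}\,\frac1{z-n^2}.$$
For nonreal $z$ we have $\operatorname{Im}q(z)\ne0$, and $q'<0$ on the real axis away from the poles. Since $\mathcal D(s)=-\pi s^2+O(s^3)$, we have $q(\frac14)=0$. Hence in $\operatorname{Re}\nu>\frac12$ there is one simple zero in each interval $(k,k+1)$, $k\ge1$, and no other zero. The corresponding $\mu=\nu-\frac12$ solves (1.2), so $\tan\pi\mu>0$ and $\mu\in(k,k+\frac12)$. ∎

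## 3. Conformal coordinates

**Proposition 3.1.** Let $(u,K)$ be a $\Lambda$-tip. After replacing $u$ by $\pm u+\text{const}$, there is a conformal map $F$ of a half-disc into $B\setminus K$ with the following properties.

1. Its image contains $B_r\setminus K$ for some $r>0$, and $F(0)=0$. The positive and negative axes correspond to the upper and lower sides of $K$.
2. $F'(\zeta)=2\zeta e^{h(\zeta)}$, where $h$ is continuous up to the diameter and $h=O(|\zeta|^\delta)$ for some $\delta\in(0,1)$.
3. On the diameter, $\partial_x(u\circ F)=\sqrt{2/\pi}\,(1+V)$, where $V\in C^{0,a}_\sigma$ for all $a<1$ and $\sigma<3$. If $\Lambda=0$, then $u\circ F=\sqrt{2/\pi}\operatorname{Re}\zeta$.

*Proof.* Write the arclength parametrization of $K$ as $z(\ell)=\ell M(\ell)$, where $M(\ell)=\int_0^1z'(t\ell)\,dt$. The curve $\Gamma(t)=t\sqrt{M(t^2)}$ is odd and satisfies $\Gamma(t)^2=z(t^2)$. Its derivative $z'(t^2)/\sqrt{M(t^2)}$ is Hölder continuous. Near $0$, squaring maps the region above $\Gamma$ bijectively onto the complement of $K$.

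By the Kellogg–Warschawski theorem [P, Chapter 3], this region is parametrized near $0$ by a conformal map $\omega$ of a half-disc, with $\omega'$ Hölder up to the diameter, $\omega(0)=0$ and $\omega'(0)=1$. The map $F_0=\omega^2$ has properties 1 and 2.

The even reflection $U$ of $u\circ F_0$ satisfies $|\Delta U|\le C\Lambda|\zeta|^2$ in a disc. In the Newtonian potential of $\Delta U$, subtract from the kernel its cubic Taylor polynomial at $\zeta=0$. This gives
$$U=\operatorname{Re}P+W,\qquad W=O(|\zeta|^{4-}),$$
where $P$ is a cubic polynomial, with real coefficients because $U$ is even. Rescaled interior estimates give $\nabla W=O(|\zeta|^{3-})$, with the corresponding scaled Hölder bounds. If $\Lambda=0$, we take instead $W=0$ and $P$ a real power series.

Let $b=P'(0)$. Then $u_x-iu_y=(b+o(1))/(2\sqrt z)$, with the branch cut along $K$. Insert $X(\cdot/r)$ in (1.1) and let $r\to0$. The right side tends to $0$, so (2.3) gives $b^2=2/\pi$. It remains to use $(P(\zeta)-P(0))/b$ as the new variable. ∎

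On the real axis write $h=p+i\theta$. For $x>0$ define $y(x)>0$ by $F(-y)=F(x)$. Then $y$ is $C^1$, and differentiation gives
$$\theta(-y)=\theta(x),\qquad p(x)-p(-y)=\log(yy'/x). \tag{3.1}$$
At the point $F(x)$ the tangent angle is $\theta(x)$, and
$$\ell=\int_0^x2te^{p(t)}dt,\qquad \kappa=\frac{D\theta}{2x^2e^{p}},\qquad J=\frac{y'^2(1+V(-y))^2-(1+V(x))^2}{2\pi x^2e^{2p}} . \tag{3.2}$$
Since $u^+-u^-=O(x)$, equation (2.1) becomes
$$\pi e^{p}D\theta=y'^2-1+R_0,\qquad R_0=O(x^{3-}),\qquad R_0=0\ \text{ if }\Lambda=0. \tag{3.3}$$

Write $y=x(1+\rho)$, so that $y'=1+(D+1)\rho$, and put $m=|\rho|+|D\rho|$. From $F=\zeta^2(1+O(|\zeta|^\delta))$, (3.1) and (3.3) we get
$$m+|\theta|+|D\theta|=O(x^\delta). \tag{3.4}$$
By (3.1), the bounds on $\theta$ and $D\theta$ also hold on the negative axis. Lemma 2.1 then gives $h\in C^{0,a}_\delta$ for every $a<1$.

If $\Lambda=0$, we have more:
$$h,\rho\in C^{j,a}_\delta\quad\text{for all }j. \tag{3.5}$$
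Indeed, suppose this holds for some $j$. Then (3.1) gives $y'-1\in C^{j,a}_\delta$, so $\rho\in C^{j+1,a}_\delta$. Next, (3.3) and (3.1) give $\theta\in C^{j+1,a}_\delta$ on both half-axes, and Lemma 2.1 gives the same for $h$.

Now set $G(\zeta)=h(\zeta)-\overline{h(-\bar\zeta)}$. Then $G(-\bar\zeta)=-\overline{G(\zeta)}$, and
$$G(x)=p(x)-p(-x)+i(\theta(x)+\theta(-x)).$$
Using $|h(-y)-h(-x)|\le C_ax^\delta|\rho|^a$, we rewrite (3.1) and (3.3), for $x>0$, as
$$\pi D\theta=2(D+1)\rho+R_1,\qquad \operatorname{Re}G=(D+2)\rho+R_2,\qquad \operatorname{Im}G=2\theta+R_3, \tag{3.6}$$
where
$$|R_1|+|R_2|+|R_3|\le C_a\,x^\delta m^a+C|R_0|\qquad\text{for all }a<1. \tag{3.7}$$
If $\Lambda=0$, then $a=1$ is allowed in (3.7), by (3.5).

## 4. Asymptotics and unique continuation

### The linear problem

Put $b_k=\pi s_k/(2s_k+2)$. The equation $\mathcal D(s_k)=0$ says that
$$(s_k+2)b_k=2\tan(\pi s_k/2). \tag{4.1}$$

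**Lemma 4.1.** Suppose that $R_1,R_2,R_3=O(x^{\beta-})$ for some $\beta>\delta$. Then there are real numbers $c_k$ such that, for $j=0,1$,
$$D^j\Big(\theta-\sum_{s_k<\beta}c_kx^{s_k}\Big)=O(x^{\beta-}),\qquad D^j\Big(\rho-\sum_{s_k<\beta}b_kc_kx^{s_k}\Big)=O(x^{\beta-}).$$

*Proof.* Fix a smooth cutoff $\chi$ with small support, equal to $1$ near $0$. Put $\hat f(s)=\int_0^\infty\chi f\,x^{-s-1}dx$, initially for $0<\operatorname{Re}s<\delta$. Then
$$\widehat{Df}=s\hat f-\int_0^\infty f\,D\chi\;x^{-s-1}dx .$$
The last term is entire, bounded on vertical strips, and square integrable on vertical lines.

Let $A(s,\varphi)$ and $B(s,\varphi)$ be the transforms of $\operatorname{Re}G$ and $\operatorname{Im}G$ along the ray $\arg\zeta=\varphi$. By the Cauchy–Riemann equations, $\partial_\varphi A+sB$ and $\partial_\varphi B-sA$ are entire in $s$ and bounded on vertical strips, uniformly in $\varphi$. Also $A(s,\frac\pi2)=0$. Integrate the $\varphi$-derivative of
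$$A\cos\big(s(\tfrac\pi2-\varphi)\big)-B\sin\big(s(\tfrac\pi2-\varphi)\big)$$
over $(0,\frac\pi2)$. We obtain
$$A(s,0)\cos\tfrac{\pi s}2-B(s,0)\sin\tfrac{\pi s}2=H(s),$$
where $H$ is entire and $|H(s)|\le Ce^{\pi|\operatorname{Im}s|/2}/(1+|s|)$ on vertical strips.

Transforming (3.6) gives
$$\pi s\hat\theta=2(s+1)\hat\rho+T_1,\qquad A(s,0)=(s+2)\hat\rho+T_2,\qquad B(s,0)=2\hat\theta+T_3 .$$
The $T_i$ are holomorphic in $0<\operatorname{Re}s<\beta$, bounded on closed substrips, and square integrable on vertical lines by Plancherel's theorem. Eliminating $A$, $B$ and $\hat\rho$, we find
$$\mathcal D(s)\hat\theta=(s+2)\cos\tfrac{\pi s}2\,T_1+2(s+1)\big(H-T_2\cos\tfrac{\pi s}2+T_3\sin\tfrac{\pi s}2\big).$$
So $\hat\theta$ extends meromorphically to $0<\operatorname{Re}s<\beta$, with at most simple poles at the $s_k$. For large $|\operatorname{Im}s|$ we have $|\mathcal D(s)|\ge c|s|^2e^{\pi|\operatorname{Im}s|/2}$, and hence
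$$|\hat\theta|\le C|s|^{-1}\sum_i|T_i|+C|s|^{-2}.$$
Thus $\hat\theta$ tends to zero uniformly in closed substrips and is integrable on vertical lines avoiding the poles. We may therefore move the contour to the right in $\chi\theta=\frac1{2\pi i}\int\hat\theta(s)x^sds$. This gives the expansion of $\theta$ for $j=0$. Integrating $2(x\rho)'=\pi x\theta'-R_1$ from $0$, by parts, gives that of $\rho$.

For $j=1$, put
$$\tilde\rho=\rho-\sum b_kc_kx^{s_k},\qquad \tilde G=G-\sum\frac{2ic_k(\zeta/i)^{s_k}}{\cos(\pi s_k/2)} .$$
By (3.6), $\operatorname{Im}\tilde G=O(|x|^{\beta-})$ on both half-axes. Fix a non-integer $\gamma\in(0,\beta)$. Interpolation with the bound in $C^{0,1/2}_\delta$ gives $\operatorname{Im}\tilde G\in C^{0,a}_\gamma$ for some small $a>0$. By Lemma 2.1, $\tilde G=P+O(|\zeta|^\gamma)$ with $\deg P<\gamma$. By (3.6) and (4.1),
$$(D+2)\tilde\rho=P+O(x^\gamma).$$
Multiply by $x$ and integrate from $0$. Since $\tilde\rho=O(x^\gamma)$, we find $P=0$. Hence $D\tilde\rho=O(x^\gamma)$. The first equation in (3.6) now gives the expansion of $D\theta$. ∎

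### Proof of Theorem A

Suppose that $m=O(x^{\gamma-})$. By (3.7), Lemma 4.1 applies with $\beta=\min(\gamma+\delta,3)$. If $\beta\le s_1$, it yields $m=O(x^{\beta-})$. Start from $\gamma=\delta$. Since $s_1<3$, after finitely many steps we reach $\beta>s_1$, and then
$$m+|\theta|+|D\theta|=O(x^{s_1}). \tag{4.2}$$
So (3.4) and its consequences hold for every $\delta<1$. As $s_1>2$, we may take $\delta>3-s_1$. One more application of the lemma gives
$$D\theta=s_1c_1x^{s_1}+O(x^{3-}).$$
Since $p=O(x^\delta)$ and $\ell=x^2(1+O(x^\delta))$, the expansion of $\kappa$ follows from (3.2). In particular $K$ is $C^{1,1}$.

We next show that $J\in C^{0,\alpha_1}$ as a function of $\ell$. By (4.2), (3.1) and Lemma 2.1,
$$h=p_1\zeta+p_2\zeta^2+h_1,\qquad p_1,p_2\in\mathbb R,\quad h_1\in C^{0,1/2}_{s_1}.$$
By (3.1),
$$\log(yy'/x)=p_1(x+y)+p_2(x^2-y^2)+h_1(x)-h_1(-y).$$
The left side is $O(x^{s_1})$, so $p_1=0$. Since $\rho\in C^{0,1/2}_{s_1}$ by (4.2), the identity shows that $y'-1\in C^{0,1/2}_{s_1}$. Also $V\in C^{0,1/2}_{s_1}$. By (3.2), $J\in C^{0,1/2}_{s_1-2}$ as a function of $x$. As a function of $\ell$, therefore, $J\in C^{0,1/2}_{\alpha_1}\subset C^{0,\alpha_1}$.

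If $\Lambda=0$, then $\kappa=J$. For minimizers with $g\in C^{0,\alpha_1}$, use (2.2) and the fact that $u^\pm$ are $\frac12$-Hölder in $\ell$. ∎

### Proof of Theorem B

Now $R_0=0$, so the iteration continues with $\beta=\gamma+\delta$ for as long as all the coefficients $c_k$ vanish.

*Case 1: a nonzero coefficient appears.* Let $k$ be the least such index. By (3.2),
$$\ell\kappa(\ell)-c\,\ell^{\mu_k}=O(\ell^{\mu_k+\varepsilon})$$
for some $c\ne0$ and $\varepsilon>0$. By (3.5), all derivatives $(\ell\,d/d\ell)^j$ of the left side are bounded. By interpolation on dyadic intervals, they are all $O(\ell^{\mu_k+\varepsilon/2})$. So (1.3) holds and may be differentiated any number of times. It follows that $\kappa\in C^{k-1,\alpha_k}$, and that $\kappa\notin C^{k-1,\alpha}$ for $\alpha>\alpha_k$.

*Case 2: no nonzero coefficient appears.* Then $m$, $\theta$ and $D\theta$ vanish to infinite order at $0$. By (3.6), so does $G$ on the real axis. By interpolation and Lemma 2.1(b), $G$ vanishes to infinite order in the half-disc.

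For small $r>0$ and integers $N\ge1$, put $\|f\|_N^2=\int_0^rf^2x^{-2N}dx$. Apply Cauchy's theorem to $G^2\zeta^{-2N}$ on the half-disc of radius $r$ and take real parts. Since $\operatorname{Re}(G^2)$ is even on the real axis, we get
$$\|\operatorname{Re}G\|_N\le\|\operatorname{Im}G\|_N+Cr^{-N}.$$
For $f=\theta$ or $f=\rho$, integration by parts gives
$$2\int_0^rf\,Df\,x^{-2N}dx=f(r)^2r^{1-2N}+(2N-1)\|f\|_N^2 ,$$
and hence $\|f\|_N\le\frac2{2N-1}\|Df\|_N$. Also $|D\theta|\le Cm$ by (3.3). Using (3.6), and (3.7) with $a=1$, we obtain
$$\|D\rho\|_N\le2\|\rho\|_N+2\|\theta\|_N+Cr^\delta\|m\|_N+Cr^{-N}\le C\big(N^{-1}+r^\delta\big)\|D\rho\|_N+Cr^{-N},$$
with $C$ independent of $N$ and $r$.

Fix $r$ with $Cr^\delta<\frac14$. Then $\int_0^r(D\rho)^2(r/x)^{2N}dx$ stays bounded as $N\to\infty$. So $D\rho=0$ on $(0,r)$. Hence $\rho=0$ and $\theta=0$ there, and $K$ is straight near $0$. ∎

### Proof of Corollary E

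Tips are covered by Theorem A. At regular points the claim follows from (2.1), (2.2) and boundary estimates for the Neumann problem.

At a triple junction, placed at $0$, the arcs are $C^{1,a}$ and bound sectors of opening $2\pi/3$ [DF, Theorem 1.3.3]. The map $z\mapsto z^{3/2}$ sends each sector to a domain with Hölder continuous tangent. As in Proposition 3.1, the sector has a conformal parametrization $F$ with $|F'|\asymp|\zeta|^{-1/3}$. The even reflection of $u\circ F$ has Laplacian $O(|\zeta|^{-2/3})$, which lies in $L^q$ for some $q>2$. So its gradient is bounded, and $|\nabla u|\le C|z|^{1/2}$.

By (2.1) the arcs are $C^{1,1}$. Rescaled boundary estimates then give $\nabla u^\pm\in C^{0,1/2}_{1/2}\subset C^{0,1/2}$ along each arc, and (2.2) finishes the proof. ∎

## 5. Construction of curved critical tips

**Proposition 5.1.** For every $k\ge1$ and $c\ne0$ there is a critical tip satisfying (1.3).

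*Proof.* Dilations and reflection change $c$ by an arbitrary nonzero factor, so it suffices to realize one $c\neq0$. Put $s=s_k$. Fix $a\in(0,1)$ and $\gamma\in(s,2k+1)$, and note that $\gamma<2s$. In this proof the weighted norms are taken over all scales, and $\mathcal S$ is defined with $n=2k+1$.

*Step 1: the linear operator.* For $f$ on $(0,\infty)$, let $Tf$ be the real part, on $(0,\infty)$, of $\mathcal S$ applied to the even extension of $f$:
$$Tf(x)=\frac1\pi\,\mathrm{p.v.}\int_0^\infty\Big(\frac xt\Big)^n\frac{2t\,f(t)}{t^2-x^2}\,dt .$$
A classical integral gives $Tx^\sigma=\tan(\pi\sigma/2)x^\sigma$ for $2k<\operatorname{Re}\sigma<2k+1$. If $\vartheta$ is real on $\mathbb R$ and $p=\operatorname{Re}\mathcal S\vartheta$, then splitting $\vartheta$ into even and odd parts gives
$$p(x)-p(-x)=T\big(\vartheta+\vartheta(-\,\cdot)\big)(x). \tag{5.1}$$

Define
$$L(\theta,\rho)=\big(\pi D\theta-2(D+1)\rho,\ (D+2)\rho-2T\theta\big).$$
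By (4.1), $L(x^s,b_kx^s)=0$. After conjugation by $x^\gamma$, and in the variable $\log x$, the operator $L$ is the Fourier multiplier
$$\begin{pmatrix}\pi\sigma&-2(\sigma+1)\\-2\tan(\pi\sigma/2)&\sigma+2\end{pmatrix},\qquad\sigma=\gamma+it .$$
Its determinant $\mathcal D(\sigma)/\cos(\pi\sigma/2)$ never vanishes, by Lemma 2.2. The $j$-th derivative in $t$ of the inverse matrix is $O((1+|t|)^{-1-j})$. By the multiplier theorem in Hölder spaces, $L:(C^{1,a}_\gamma)^2\to(C^{0,a}_\gamma)^2$ is an isomorphism.

*Step 2: a fixed point.* Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\varepsilon>0$ be small, and let $Z$ lie in the closed ball $\mathcal B$ of radius $\varepsilon$ in $(C^{1,a}_\gamma)^2$. Put
$$(\theta,\rho)=\varepsilon(x^s,b_kx^s)+Z,\qquad y=x(1+\chi\rho).$$
Then $y$ is a diffeomorphism of $(0,\infty)$, equal to the identity for $x\geq1$. For $x>0$ define $\vartheta(x)=\vartheta(-y(x))=\theta(x)$, and put
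$$h=\mathcal S\vartheta,\qquad p=\operatorname{Re}h,\qquad d(x)=\vartheta(-x)-\theta(x).$$
The function $\vartheta-\varepsilon|x|^s$ has norm $O(\varepsilon)$ in $C^{1,a}_\gamma(\mathbb R)$. Since $\lceil s\rceil=\lceil\gamma\rceil=n$, Lemma 2.1 shows that $h$ is well defined and has norm $O(\varepsilon)$ in $C^{1,a}_s$ on $[-2,2]$. Set
$$N_1=\chi\big[e^{-p}(y'^2-1)-2(y'-1)\big],$$
$$N_2=\chi\big[(D+2)(\chi\rho)-\log(yy'/x)+p(-x)-p(-y)+Td\big].$$

We claim that $N=(N_1,N_2)$ has norm $O(\varepsilon^2)$ in $(C^{0,a}_\gamma)^2$. Use the formula
$$f(y)-f(x)=(y-x)\int_0^1f'(x+t(y-x))\,dt$$
and its analogue for $y^{-1}$. It shows that $d$ and $p(-x)-p(-y)$ have norm $O(\varepsilon^2)$ in $C^{0,a}_{2s}$. The same holds for $N_1$ and for $(D+2)(\chi\rho)-\log(yy'/x)$, since their linear parts cancel. All these functions vanish for $x\ge1$, and $\gamma<2s$. As $T$ is bounded on $C^{0,a}_\gamma$, the claim follows.

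For small $\varepsilon$, the map $Z\mapsto L^{-1}N$ therefore sends $\mathcal B$ into itself. With the topology of locally uniform convergence, $\mathcal B$ is compact and convex. The map is continuous in this topology. Indeed, convergence in $\mathcal B$ implies convergence in $C^1_{\rm loc}$, and the weighted bounds allow passage to the limit in $\mathcal S$ and $T$. So every limit point of the images solves the limiting linear equation, whose solution is unique.

The Schauder–Tychonoff theorem gives a fixed point, for which $L(\theta,\rho)=N$. For $x<\frac12$, the first component of this equation is (3.3) with $R_0=0$. By (5.1), the second component is $p(x)-p(-y)=\log(yy'/x)$. So $h$ satisfies (3.1) and (3.3).

*Step 3: reconstruction.* Put $F(\zeta)=\int_0^\zeta2te^{h(t)}dt$. By (3.1), $F(-y(x))=F(x)$ for small $x>0$. The map $\omega=\zeta(F/\zeta^2)^{1/2}$ is $C^1$ up to the real axis, with $\omega'(0)=1$, so it is injective on a small closed half-disc. Since $\omega(-y)=-\omega(x)$, it sends the diameter to a graph that is symmetric about $0$ near $0$. Hence, near $0$, $F=\omega^2$ is a conformal map onto the complement of the arc $K=\{F(x):x\ge0\}$. By (3.2), this arc satisfies (1.3) with $c=\varepsilon\mu_k$.

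Let $u=\sqrt{2/\pi}\operatorname{Re}F^{-1}$. By conformal invariance, $u$ is harmonic with Neumann conditions in the weak sense. Equation (3.3) says that $\kappa=J$. Thus for all small $r$,
$$\delta E(u,K)[X]=\delta E(u,K)\big[\chi(|\cdot|/r)X\big].$$
As $r\to0$, the right side tends to $\delta E(u_0,K_0)[\chi(|\cdot|)X(0)]$, which vanishes by (2.3). So $(u,K)$ is a critical tip. ∎

## 6. Critical tips are minimizers

### Second variation with a moving tip

Fix $R>1$ and let $S=\{re^{i\varphi}:0<r<R,\ 0<\varphi<2\pi\}$. Let $\xi:[0,R]\to\mathbb C$ have small Lipschitz constant. The map $\Phi_\xi(z)=z+\xi(|z|)$ is bi-Lipschitz from $B_R$ onto $B_R+\xi(R)$, and sends the slit to the arc $r\mapsto r+\xi(r)$. Write $A+iB=\xi'e^{-i\varphi}$. The energy of $\phi\circ\Phi_\xi^{-1}$ with this crack is
$$\mathcal E(\phi,\xi)=\int_S\Big[\frac{(\phi_r-B\phi_\varphi/r)^2}{1+A}+(1+A)\frac{\phi_\varphi^2}{r^2}\Big]+\int_0^R|1+\xi'|\,dr .$$

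Let $Q(\psi,\eta)$ be the quadratic term in the expansion of $\mathcal E(u_0+\psi,\eta)$, where $\eta=\eta_1+i\eta_2$. The polar components of $\nabla u_0$ are
$$(P_1,P_2)=(2\pi r)^{-1/2}\big(\cos\tfrac\varphi2,-\sin\tfrac\varphi2\big),$$
and those of $\nabla w_0$ are $(-P_2,P_1)$. With $A+iB=\eta'e^{-i\varphi}$, the quadratic term of the bulk integrand is
$$(\psi_r-AP_1-BP_2)^2+(\psi_\varphi/r+AP_2-BP_1)^2-(AP_2-BP_1)^2 .$$
Here $AP_1+BP_2=\eta_1'P_1-\eta_2'P_2$ and $BP_1-AP_2=\eta_1'P_2+\eta_2'P_1$. The last square integrates to $\frac12\int|\eta'|^2dr$, and the length contributes $\frac12\int\eta_2'^2dr$. Therefore
$$Q(\psi,\eta)=\int_S|\nabla\psi-\eta_1'\nabla u_0-\eta_2'\nabla w_0|^2-\frac12\int_0^R\eta_1'^2\,dr .$$
Put $\|(\psi,\eta)\|^2=\int_S|\nabla\psi|^2+\int_0^R|\eta'|^2dr$.

**Lemma 6.1.** Let $\psi\in H^1(S)$ vanish near $r=R$. Let $\eta\in H^1(0,R)$, with $\eta_1=q(1-r)_+$ for some $q\in\mathbb R$. Then $Q(\psi,\eta)\ge c_R\|(\psi,\eta)\|^2$, where $c_R>0$ depends only on $R$.

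*Proof.* Split $\psi=\psi_o+\psi_e$ into its odd and even parts under $\varphi\mapsto2\pi-\varphi$. Since $u_0$ is odd and $w_0$ is even, $Q=Q_o+Q_e$, where $Q_o=Q(\psi_o,\eta_1)$ and $Q_e=Q(\psi_e,i\eta_2)$.

*Odd part.* Let $f(r)=\pi^{-1/2}\int_0^{2\pi}\psi_o\cos\frac\varphi2\,d\varphi$. Green's formula gives
$$Q_o=\int_S|\nabla\psi_o|^2+\sqrt2\,qf(1)+\tfrac12q^2 .$$
Project the radial and angular derivatives on $\cos\frac\varphi2$ and $\sin\frac\varphi2$ respectively. This gives
$$\int_S|\nabla\psi_o|^2\ge\int_0^R\Big(f'^2+\frac{f^2}{4r^2}\Big)r\,dr\ge\frac R{R-1}f(1)^2 .$$
For the last step, note that when $f(1)$ is given and $f(R)=0$, the minimizer is a multiple of $r^{1/2}$ on $(0,1)$ and of $Rr^{-1/2}-r^{1/2}$ on $(1,R)$. Hence
$$Q_o\ge\big(1-\sqrt{1-1/R}\big)\Big(\int_S|\nabla\psi_o|^2+\tfrac12q^2\Big).$$

*Even part.* Now let $f(r)=\pi^{-1/2}\int_0^{2\pi}\psi_e\cos\varphi\,d\varphi$. The same coefficient of $w_0$ is $c_0\sqrt r$, with $c_0\ne0$. Projecting on $\cos\varphi$ and $\sin\varphi$ gives
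$$Q_e\ge\int_0^R(Y_1^2+Y_2^2)\,r\,dr,\qquad Y_1=f'-\frac{c_0\eta_2'}{2\sqrt r},\qquad Y_2=\frac fr-\frac{c_0\eta_2'}{\sqrt r}.$$
We have $f(R)=0$. Also $f(0+)=0$, because $f$ is in $H^1$ as a function of $\log r$. So
$$\int_0^R\Big(Y_1-\frac{Y_2}2\Big)^2r\,dr=\int_0^R\Big(f'-\frac f{2r}\Big)^2r\,dr=\int_0^R\Big(f'^2+\frac{f^2}{4r^2}\Big)r\,dr .$$
Thus $Q_e$ controls $\int f^2r^{-1}dr$. Through $Y_2$ it controls $\int\eta_2'^2dr$, and then, by its definition, it controls $\int_S|\nabla\psi_e|^2$. ∎

The bulk integrand of $\mathcal E$ is exactly quadratic in $\nabla\phi$, with coefficients smooth in $\xi'$. Suppose that
$$|\xi'|\le\varepsilon,\qquad|\eta'|\le\varepsilon,\qquad|\nabla\phi-\nabla u_0|\le\varepsilon r^{-1/2}. \tag{6.1}$$
Expand the bulk integrand at $(\phi,\xi)$ with increment $(\psi,\eta)$. The remainder after the linear term differs from the quadratic term computed above by at most $C\varepsilon(|\nabla\psi|^2+|\eta'|^2/r)$. For the length integrand the corresponding error is at most $C\varepsilon|\eta'|^2$. So, for small $\varepsilon$ and $(\psi,\eta)$ as in Lemma 6.1,
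$$\mathcal E(\phi+\psi,\xi+\eta)\ge\mathcal E(\phi,\xi)+d\mathcal E(\phi,\xi)[\psi,\eta]+\tfrac12c_R\|(\psi,\eta)\|^2 . \tag{6.2}$$

### Known results used below

**(F1)** [AFP, Chapters 7 and 8]. Call $v\in SBV$ a quasi-minimizer if perturbations supported in any disc of radius $t$ lower $E$ by at most $C_0t^2$. Such a function satisfies $\mathcal H^1(\overline{S_v}\setminus S_v)=0$ and a uniform lower density bound. Consider a small disc centred on $\overline{S_v}$, in which the scaled Dirichlet energy and the scaled distance of $S_v$ from a line are small. Then $\overline{S_v}$ is a $C^{1,1/4}$ graph, with uniform bounds, in a smaller disc.

**(F2)** The pair $(u_0,K_0)$ minimizes $E$ in $\mathbb R^2$ [BD]. Blow-up sequences of minimizers subconverge to generalized global minimizers [DF, Theorem 2.2.3], whose cracks have at most one unbounded component [DF, Corollary 4.4.3]. If all components but one lie in a compact set, then either the crack is empty, a line or a triple junction, or the pair is $(u_0,K_0)$ up to symmetries [DF, Theorem 1.4.6].

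**(F3)** [DF, Theorem 1.3.3]. If the crack of a minimizer is Hausdorff close to a diameter, a triple junction or a radius, then it is $C^{1,a}$-diffeomorphic to that model in a smaller disc.

**(F4)** [DFG, Theorem 2.1]. There are universal $\varepsilon_0$ and $C$ with the following property. If the crack of a minimizer of $E$ in $B_1$ is $\{re^{i\alpha(r)}\}$, with $r|\alpha'|+r^2|\alpha''|\le\varepsilon_0$, then $|\kappa|\le C$.

### Proof of Theorem C

Normalize $u$ as in Proposition 3.1. Let $r_j\to0$, $u_j=r_j^{-1/2}u(r_j\,\cdot)$ and $K_j=K/r_j$. In $B_{12}$, the set $K_j$ is the graph of a function $f_j$, and $f_j\to0$ in $C^2$. The $u_j$ are uniformly bounded, $u_j\to u_0$ in $L^1$, and $E(u_j;B_{12})\to E(u_0;B_{12})$.

Let $v_j$ minimize
$$E(v;B_{12})+\int_{B_{12}\setminus B_1}|v-u_j|$$
among all $v\in SBV(B_{12})$ equal to $u_j$ outside $B_{11}$. Truncation and Ambrosio's compactness theorem give existence, with $\|v_j\|_\infty\le\|u_j\|_\infty$. The $v_j$ are quasi-minimizers in $B_{11}$ with a uniform constant, and they are minimizers of $E$ in $B_1$. It therefore suffices to prove that $v_j=u_j$ in $B_1$ for large $j$. Write $\tilde K_j=\overline{S_{v_j}}$.

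*Step 1: $v_j\to u_0$.* Let $v$ be a subsequential $L^1$ limit. Comparison with $u_j$, lower semicontinuity and the minimality of $u_0$ give
$$E(v;B_{12})+\int_{B_{12}\setminus B_1}|v-u_0|\le E(u_0;B_{12})\le E(v;B_{12}).$$
So $v=u_0$ outside $B_1$, and $v$, extended by $u_0$, is a minimizer in $\mathbb R^2$. By (F2), $v=u_0$.

The total energies converge, and each of the two terms of $E$ is lower semicontinuous on open sets. Hence $\nabla v_j\to\nabla u_0$ in $L^2$ and the length measures converge. By the density bound, $\tilde K_j\to K_0$ locally in $B_{11}$ in the Hausdorff sense.

*Step 2: in $B_{10}$, the set $\tilde K_j$ is the graph of a function $\tilde f_j$ defined for $t\ge q_j$, with $q_j\to0$ and $\|\tilde f_j\|_{C^1}\to0$.*

Away from the origin this follows from (F1), with uniform $C^{1,1/4}$ bounds. There $|\Delta v_j|\le\frac12$ with Neumann conditions. So $v_j$ has uniform $C^{1,1/4}$ bounds on each side of the crack, and the traces of $v_j$ and $\nabla v_j$ converge locally uniformly to those of $u_0$ and $\nabla u_0$.

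Near the origin, (F3) shows that $\tilde K_j$ is a single $C^{1,a}$ arc with an endpoint $z_j$, and necessarily $z_j\to0$. Take any scales $t_j\to0$ and blow up $v_j$ about $z_j$. The limit crack contains $0$ and has only unbounded components. By (F2) it is a line, a triple junction or a half-line. Since $z_j$ is an endpoint, (F3) forces the limit to be a half-line issuing from $0$.

On annuli, the rescaled cracks converge in $C^2$, by (F1), the equation $\kappa=J$ and Schauder estimates. The same is true for scales $t_j\le\frac18$ that do not tend to zero. As the scales are arbitrary, $\tilde K_j\cap B_{1/8}(z_j)$ satisfies the hypothesis of (F4) for large $j$. Its tangent angle is thus uniformly Lipschitz. Since this angle tends to $0$ away from the origin, it tends to $0$ uniformly. This proves Step 2.

*Step 3: $\tilde f_j=f_j$ on $[3,8]$ for large $j$.* Consider points of $[2,9]$ where $\tilde f_j>f_j$. The function $u_j$ is smooth near the corresponding points of $\tilde K_j$. As in (2.2), inner variations show that the curvature of $\tilde K_j$ there is
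$$|\nabla v_j^-|^2-|\nabla v_j^+|^2+|v_j^--u_j|-|v_j^+-u_j|=2\sqrt{2t/\pi}+o(1).$$
Put
$$\sigma_j=\frac{\tilde f_j'}{(1+\tilde f_j'^2)^{1/2}}-\frac{f_j'}{(1+f_j'^2)^{1/2}} .$$
This function has the sign of $\tilde f_j'-f_j'$ and tends to $0$ uniformly. For large $j$ it satisfies $\sigma_j'\ge1$ on $\{\tilde f_j>f_j\}\cap[2,9]$.

Suppose that $\tilde f_j(t_0)>f_j(t_0)$ for some $t_0\in[3,8]$. If $\sigma_j(t_0)\ge0$, then $\tilde f_j-f_j$ increases on $[t_0,t_0+1]$, and $\sigma_j(t_0+1)\ge1$. If $\sigma_j(t_0)\le0$, then similarly $\sigma_j(t_0-1)\le-1$. Both are impossible for large $j$. The case $\tilde f_j<f_j$ is symmetric.

*Step 4: $v_j=u_j$ on $\{5\le|z|\le6\}$ for large $j$.* We use the nondegeneracy argument from the obstacle problem [C]. In $\{4<|z|<7\}$ the two cracks coincide, and $d_j=v_j-u_j\to0$ uniformly. Where $d_j>0$ we have $\Delta d_j=\frac12$, with Neumann conditions on the crack.

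Pull $d_j$ back by the conformal map $F_j(\zeta)=r_j^{-1}F(r_j^{1/2}\zeta)$, which tends to $\zeta^2$ in $C^1$, and reflect evenly. We obtain a continuous function $\hat d_j$ on $\{2.1\le|\zeta|\le2.6\}$, with $\Delta\hat d_j\ge4$ on $\{\hat d_j>0\}$.

Suppose that $\hat d_j(\zeta_0)>0$ with $2.2\le|\zeta_0|\le2.5$. The maximum principle for $\hat d_j-|\zeta-\zeta_0|^2$ on $\{\hat d_j>0\}\cap B_{1/10}(\zeta_0)$ gives $\sup\hat d_j\ge\frac1{100}$. This is false for large $j$. The same argument applies to $-d_j$.

*Step 5: conclusion.* Take $R=\frac{11}2$ and put
$$\xi(r)=if_j(r),\qquad \tilde\xi(r)=q_j(1-r)_++i\tilde f_j\big(r+q_j(1-r)_+\big),\qquad\eta=\tilde\xi-\xi .$$
By Step 3, $\eta=0$ on $[3,R]$. So $\Phi_\xi$ and $\Phi_{\tilde\xi}$ map $B_R$ onto the same disc $B'$, whose boundary lies in $\{5<|z|<6\}$. They send the slit to $K_j\cap B'$ and $\tilde K_j\cap B'$ respectively. Put
$$\phi=u_j\circ\Phi_\xi,\qquad\psi=v_j\circ\Phi_{\tilde\xi}-\phi .$$
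By Step 4, $\psi$ vanishes near $r=R$. By Step 2 and Proposition 3.1, (6.1) holds with $\varepsilon\to0$ as $j\to\infty$.

We claim that $d\mathcal E(\phi,\xi)[\psi,\eta]=0$. The $\psi$-part is an outer variation of $u_j$, so it vanishes. If $\eta$ is smooth, constant near $0$ and zero near $R$, the $\eta$-part is the inner variation along the $C^1_c$ field $\eta(|\Phi_\xi^{-1}|)$, so it vanishes too. Our $\eta$ is an $H^1$ limit of such functions, and the first variation is continuous in $\eta'\in L^2$. This proves the claim.

Now (6.2) gives
$$E(v_j;B')\ge E(u_j;B')+\tfrac12c_R\|(\psi,\eta)\|^2 .$$
On the other hand, replacing $v_j$ by $u_j$ in $B'$ creates no new jump, by Step 4, and does not increase the penalty. So $E(v_j;B')\le E(u_j;B')$. Hence $\psi=0$ and $\eta=0$, which means that $v_j=u_j$ in $B'\supset B_1$. Thus $u$ minimizes $E$ in $B_{r_j}$ for large $j$. ∎

Theorem D follows from Proposition 5.1 and Theorem C.
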